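\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\di}{\partial_{\infty}}
\newcommand{\sub}{\subset}
\newcommand{\sm}{\setminus}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cdim}{\operatorname{cdim}}
\newcommand{\asdim}{\operatorname{asdim}}

\begin{document}

\title{Locally self-similar spaces and rough isometric\\
embeddings into products of trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We strengthen the theorem of Buyalo and Lebedeva on locally self-similar
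spaces: the coverings at all scales can be organized into nested families
whose total multiplicity is prescribed up to a bounded error. It follows that
a hyperbolic group $G$ with $\dim\di G=n$ embeds into the $\ell^1$-product of
$n+1$ trees with a purely additive error, and is roughly isometric to a
CAT(0) cube complex of dimension $n+1$. The least distortion of an embedding
of $G$ into the $\ell^p$-product of $n+1$ trees is exactly $(n+1)^{1-1/p}$,
and binary trees approach this value. Finally, the formula $\asdim G=n+1$
holds with the control function $4r+C$, whose slope depends neither on the
group nor on the dimension.
\end{abstract}

\tableofcontents

\section{Introduction}

Following \cite{BL}, a metric space $Z$ is called {\em locally similar} to a
metric space $Y$ if the following holds for some $\mu\ge1$ and all large $R$:
each subset of $Z$ of diameter at most $\min\{1,\diam Y/\mu\}/R$ has a map to
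$Y$ that multiplies every distance by a factor between $R/\mu$ and $\mu R$.
Buyalo and Lebedeva proved that for compact $Y$ this forces
$\cdim Z\le\dim Y$, where $\cdim$ is the capacity dimension.

A {\em graded family in $N$ colors} is an indexed family of nonempty open
subsets of $Z$, each member of which has a {\em level} $j\in\{1,2,\dots\}$
and a {\em color} $a\in\{1,\dots,N\}$. A member $U$ {\em cuts} a set $B$ if
$B$ meets both $U$ and $Z\sm U$. Our main result is this.

\begin{thm}\label{thm:main}
Let $Z$ be locally similar to a compact metric space $Y$ with
$\dim Y=n<\infty$ or, more generally, let $\cdim Z\le n$. Let $N>n$ and
$k=N-n$. For every sufficiently small $\la>0$ there is a graded family in $N$
colors such that for all $j\ge1$
\begin{itemize}
\item[(i)] every member of level $j$ has diameter at most $\la^j$ and contains
a ball of radius $\la^{j+1}$; if two members of one color meet, then their
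levels differ and the one of higher level lies in the other;
\item[(ii)] every set of diameter at most $\la^{j+1}$ is cut by at most $n$
members of level $\le j$;
\item[(iii)] every point lies in at least $kj$ and in at most $kj+2N$ members
of level $\le j$.
\end{itemize}
\end{thm}

For $N=n+1$ the conclusion contains the inequality $\cdim Z\le n$, see
sect.~\ref{subsect:converse}. That inequality is also the starting point of
the proof. Nested colored coverings were constructed by Buyalo \cite{Bu} and
by Lang and Schlichenmaier \cite{LS}, and we get (i) and (ii) by their
method. The new feature is the exact count (iii), which removes the
multiplicative constants from the applications.

Let $G$ be an infinite hyperbolic group with any word metric, and let
$n=\dim\di G$. By \cite{BL}, we have Gromov's formula $\asdim G=n+1$, and $G$
embeds quasi-isometrically into a product of $n+1$ trees. Fewer trees do not
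suffice. Buyalo, Dranishnikov and Schroeder \cite{BDS} showed that the trees
can be taken binary. In these results the multiplicative constants depend on
the group. A map is {\em rough isometric} if it changes all distances by a
bounded amount, and a {\em rough isometry} if, in addition, its image is
coarsely dense.

\begin{thm}\label{thm:rough}
There are simplicial trees $T_1,\dots,T_{n+1}$, maps $f_a:G\to T_a$ and a
constant $C$ such that for all $x,y\in G$
$$|xy|-C\le\sum_{a=1}^{n+1}|f_a(x)f_a(y)|\le|xy|+C.$$
\end{thm}

\begin{thm}\label{thm:cube}
The group $G$ is roughly isometric to the $1$-skeleton of a {\rm CAT(0)} cube
complex of dimension $n+1$.
\end{thm}

The dimension cannot be lowered, since by \cite{Wr} it bounds the asymptotic
dimension from above. For $n=0$ both statements follow from Kerr's theorem on
quasi-trees \cite{Ke}. Quasi-isometries to cube complexes are due to Haglund
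and Wise \cite{HW}, see also Petyt \cite{Pe}. Chatterji and Dru\c{t}u
\cite{CD} showed that real hyperbolic spaces are roughly isometric to median
spaces.

Next we consider the other $\ell^p$-metrics, $1\le p\le\infty$, on the
product. The {\em distortion} of a quasi-isometric embedding $f$ is the
infimum of $\beta/\alpha$ over all $\alpha,\beta>0$ such that
$\alpha|xy|-C\le|f(x)f(y)|\le\beta|xy|+C$ for some $C$ and all $x,y$. An
embedding $f=(f_a)$ into a product of trees is {\em quasi-median} if each
$f_a$ maps every geodesic $xy$ into a uniformly bounded neighborhood of the
segment $f_a(x)f_a(y)$.

\begin{thm}\label{thm:distortion}
\begin{itemize}
\item[(1)] The least distortion of a quasi-isometric embedding of $G$ into an
$\ell^p$-product of $n+1$ metric trees equals $(n+1)^{1-1/p}$.
\item[(2)] For every $N>n$, the least distortion of a quasi-median embedding
of $G$ into an $\ell^p$-product of $N$ metric trees equals
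$$D_{p,N}=\Bigl(\frac{N}{N-n}\Bigr)^{1-1/p}.$$
\item[(3)] For every $N>n$ and $\ep>0$, the group $G$ embeds into the
$\ell^p$-product of $N$ binary trees with distortion at most $D_{p,N}+\ep$.
\end{itemize}
\end{thm}

Thus the theorem of \cite{BDS} holds for $G$ with distortion $1+\ep$ in the
$\ell^1$-metric. For $n\ge1$ it does not hold with a purely additive error,
see Proposition~\ref{pro:proper}. We do not know whether the lower bound in
(2) extends to all quasi-isometric embeddings when $N>n+1$.

The last application is a quantitative form of Gromov's formula.

\begin{thm}\label{thm:mesh}
There is a constant $C$ such that for every $r>0$ the group $G$ has a
partition into sets of diameter at most $4r+C$, with every set of diameter at
most $r$ meeting at most $n+2$ of them. If $n\ge1$, then the factor $4$ cannot
be replaced by a number less than $3$.
\end{thm}

We have not determined the best factor between $3$ and $4$. For recent work on
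multiplicities of coverings of hyperbolic spaces, see also \cite{MT}.

The constructions behind Theorems~\ref{thm:rough}, \ref{thm:cube} and
\ref{thm:mesh} need neither a group action nor properness. We carry them out
for every visual, geodesic, hyperbolic space $X$ with $\cdim\di X\le n$.

\section{Preliminaries}

Distances are written $|xy|$, and $B_r(V)$ is the open $r$-neighborhood of a
set $V$. A family of sets is {\em $s$-separated} if any two of its members
are at distance at least $s$. Its {\em mesh} is the supremum of the diameters
of its members.

\subsection{Capacity dimension}

The inequality $\cdim Z\le n$ means that for some $\de\in(0,1)$ and all small
$\tau>0$ there are $n+1$ families of open sets of mesh at most $\tau$, each
consisting of disjoint sets, such that every ball of radius $\de\tau$ lies in
a member of one of them. We use the following results of \cite{BL}.

\begin{thm}[Buyalo--Lebedeva]\label{thm:BL}
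If $Z$ is locally similar to a compact metric space $Y$, then
$\cdim Z\le\dim Y$. If $G$ is an infinite hyperbolic group, then $\di G$ with
any visual metric is doubling, $\cdim\di G=\dim\di G$, and
$\asdim G=\dim\di G+1$.
\end{thm}

\subsection{Hyperbolic spaces}\label{subsect:hyp}

Our reference is \cite{BS}. Let $X$ be a geodesic hyperbolic space with base
point $o$. We put $|x|=|ox|$ and $(x|y)_u=\frac12(|ux|+|uy|-|xy|)$, and omit
the subscript when $u=o$. The symbol $O(1)$ denotes a quantity bounded
independently of the points involved and of the lengths $r$, $L$ appearing
later. The Gromov product extends to $X\cup\di X$, where
\begin{equation}\label{eq:delta}
(x|y)_u\ge\min\{(x|z)_u,(z|y)_u\}-O(1).
\end{equation}
We fix a visual metric on $\di X$, so that
$-\log_b|\xi\eta|=(\xi|\eta)+O(1)$ for some $b>1$.

The space $X$ is {\em visual} if for each $x\in X$ one can choose
$\xi_x\in\di X$ with $(x|\xi_x)=|x|+O(1)$. Cayley graphs of infinite
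hyperbolic groups are visual. Applying \eqref{eq:delta} to the chains
$x,\xi_x,\xi_y,y$ and $\xi_x,x,y,\xi_y$, we get
\begin{equation}\label{eq:product}
(x|y)=\min\{|x|,\,|y|,\,-\log_b|\xi_x\xi_y|\}+O(1).
\end{equation}

The Rips complex $R$ of a hyperbolic group $G$ has as simplices the subsets of
$G$ of diameter at most $d$. We fix $d$ so large that $R$ is contractible. By
Bestvina and Mess \cite{BM}, if $n=\dim\di G\ge1$, then
\begin{equation}\label{eq:BM}
H_c^{n+1}(R;\Z)\cong\check H^n(\di G;\Z)\ne0.
\end{equation}

\section{Auxiliary facts}

The first lemma is the Kolmogorov--Ostrand trick, in the form used in
\cite{BDLM}.

\begin{lem}\label{lem:ostrand}
Let $\cdim Z\le n<N$. There is $\de\in(0,1)$ such that for every
$\tau\in(0,1]$ there are $\de\tau$-separated families $\c V^1,\dots,\cV^N$ of
nonempty sets, of mesh at most $\tau$, with each point of $Z$ covered by at
least $N-n$ of them.
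\end{lem}

\begin{proof}
For $N=n+1$ and small $\tau$, take the families from the definition, replace
each set $V$ by $\{z:B_{\de\tau}(z)\sub V\}$, and discard the empty sets.
Decreasing $\de$ gives all $\tau\le1$.

Suppose that the lemma holds for $N$. Take the families for $\tau/2$, put
$s=\de\tau/6$, and enlarge each of their members $V$ to $B_s(V)$. The enlarged
families are $s$-separated and have mesh at most $\tau$. As an additional
family take all nonempty sets
$$\bigcap_{a\in S}V_a\ \sm\ \bigcup_{a\notin S}\ \bigcup_{V\in\cV^a}B_s(V),
\qquad |S|=N-n,\quad V_a\in\cV^a.$$
Two of them with the same $S$ lie in different members of some $\cV^a$. If
they come from $S\ne S'$, pick $a\in S\sm S'$; then one lies in $V_a$ and the
other misses $B_s(V_a)$. So the new family is $s$-separated. A point covered
by exactly $N-n$ enlarged families is covered by the corresponding original
ones, and hence by the new family.
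\end{proof}

The next proposition is a variant of constructions in \cite{Bu}, \cite{LS}.

\begin{pro}\label{pro:nested}
Let $\cdim Z\le n<N$. For every sufficiently small $\la>0$ there is a graded
family in $N$ colors that satisfies {\rm(i)} and {\rm(ii)} of
Theorem~\ref{thm:main}, and in which every point lies in at least $N-n$
members of each level.
\end{pro}

\begin{proof}
Take $\de$ from Lemma~\ref{lem:ostrand}, and let $\ep=\de/20$,
$\la\le\ep/4$. Let $\cV_j^a$ be the families for $\tau=\la^j/2$. For
$V\in\cV_j^a$ put
$$V'=B_{\ep\la^j}(V),\qquad V''=B_{3\ep\la^j}(V),$$
and give these sets level $j$ and color $a$. The sets $V''$ of level $j$ and
color $a$ have diameter at most $\la^j$ and are $4\ep\la^j$-separated.

Fix a color. By a {\em cluster} we mean the union of a finite collection of
sets $V''$ of this color whose intersection graph is connected. We claim that
a cluster made of sets of levels $\ge j$ has diameter at most $2\la^j$. We
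induct on the difference between the highest level involved and $j$. The sets
of levels $>j$ form subclusters of diameter at most
$2\la^{j+1}<4\ep\la^j$, none of which can meet two sets of level $j$. So there
is at most one set of level $j$, and the diameter is at most
$\la^j+4\la^{j+1}\le2\la^j$.

For $V\in\cV_j^a$, let $U(V)$ be the union of $V'$ and of all clusters of
color $a$ that meet $V'$ and are made of sets of levels $>j$. These are the
members of our family. By the claim, $U(V)\sub B_{2\ep\la^j}(V)$, so
$B_{\ep\la^j}(U(V))\sub V''$. Moreover, any set $W''$ of color $a$ and level
$>j$ that meets $U(V)$ is contained in $U(V)$. Together with the separation
property, this gives:
\begin{itemize}
\item[$(*)$] if $U$, $W$ are different members of one color, of levels
$i\le l$ respectively, then $U$ does not cut $B_{\ep\la^l}(W)$; for $i=l$
these two sets are disjoint.
\end{itemize}
Property (i) follows.

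Let $B\ne\emptyset$ and $\diam B\le\la^{j+1}<\ep\la^j$. By $(*)$, if a member
of level $i\le j$ cuts $B$, then no other member of that color with level in
$[i,j]$ meets $B$. So among the members of level $\le j$, at most one of each
color cuts $B$. For at least $N-n$ colors, $B$ lies in a set $V'$ of level
$j$, and for these colors none of them cuts $B$. This proves (ii).
\end{proof}

For the lower bounds we shall transfer a cycle from the Rips complex to other
complexes.

\begin{lem}\label{lem:cycle}
Let $G$ be a hyperbolic group with $n=\dim\di G\ge1$. Let a finite-dimensional
simplicial or cubical complex $Q$ be the union of finite contractible
subcomplexes $K(\si)$, indexed by the simplices of $R$. Suppose that
$K(\si')\sub K(\si)$ for $\si'\sub\si$, and that $\dist(\si,\si')$ is
uniformly bounded when $K(\si)$ meets $K(\si')$.

Then for every $x\in G$ there are a locally finite $(n+1)$-cycle $\zeta$ of
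$Q$ with coefficients in $\Q/\Z$ and an integral $(n+1)$-cochain $\theta$ with
the following properties. The cochain $\theta$ is supported in the union of
the $K(\si)$ with $\dist(x,\si)\le C$, where $C$ does not depend on $x$; it
vanishes on finite cycles; and $\theta(\zeta)\ne0$.
\end{lem}

\begin{proof}
By \eqref{eq:BM}, there is a finitely supported integral $(n+1)$-cocycle
$\omega$ on $R$ whose class in $H_c^{n+1}$ is nonzero. Since $\Q/\Z$ is
divisible and has elements of every finite order, some homomorphism from the
finitely supported $(n+1)$-cochains to $\Q/\Z$ kills the coboundaries of
finitely supported cochains but not $\omega$. Such a homomorphism is a locally
finite cycle $z$ with $\omega(z)\ne0$. We translate both $\omega$ and $z$ by
$x$.

The acyclic carrier theorem gives an augmentation preserving chain map
$F:C_*(R)\to C_*(Q)$ with $F(\si)$ supported in $K(\si)$. The complex $R$ is
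contractible and cocompact, so a cycle of bounded diameter bounds within a
bounded neighborhood of its support. Induction on skeleta therefore gives an
augmentation preserving chain map $H:C_*(Q)\to C_*(R)$ that sends the cells of
$K(\si)$ into a bounded neighborhood of $\si$. It also gives a chain homotopy
from $HF$ to the identity that moves supports a bounded distance. All these
maps are independent of $x$ and extend to locally finite chains. Put
$\zeta=Fz$ and $\theta=\omega\circ H$. Then $\theta(\zeta)=\omega(z)\ne0$, and
$\theta$ kills finite cycles because $R$ is acyclic.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

By Theorem~\ref{thm:BL}, we have $\cdim Z\le n$. We start from the family of
Proposition~\ref{pro:nested} and discard some of its members, which preserves
(i) and (ii). The decision is made level by level.

Let $F_j(z)$ be the number of retained members of level $\le j$ that contain
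$z$, with $F_0=0$. We retain a member $U$ of level $j$ if and only if
$$F_{j-1}(z)<kj\quad\text{for some } z\in U.$$
Let us prove by induction that $kj\le F_j\le kj+2N$.

If $F_{j-1}(z)\ge kj$, the lower bound at $z$ is clear. Otherwise every member
of level $j$ containing $z$ is retained. There are at least $k$ such members,
so $F_j(z)\ge k(j-1)+k$.

If $z$ lies in no retained member of level $j$, the upper bound at $z$ is
inherited. Suppose that $z$ lies in such a member $U$. Since
$\diam U\le\la^j$, at most $n$ members of level $\le j-1$ cut $U$. Hence the
values of $F_{j-1}$ on $U$ differ by at most $n$, and $F_{j-1}(z)<kj+n$. At
most $N$ members of level $j$ contain $z$, so $F_j(z)<kj+n+N\le kj+2N$.
\qed

\subsection{Recovering the capacity dimension}\label{subsect:converse}

Suppose that a metric space $Z$ has a family with properties (i) -- (iii) for
$N=n+1$, and let $j>3N$. By (iii), each point $z$ lies in at least $N>n$
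members with level in $(j-3N,j]$. By (ii), one of them contains
$B_{\la^{j+1}/2}(z)$. The maximal sets among the members of one color in this
range of levels are disjoint, and their diameters are at most $\la^{j-3N}$.
Thus $\cdim Z\le n$.

\section{Applications}

In sect.~\ref{subsect:rough} and \ref{subsect:cube}, $X$ is a visual,
geodesic, hyperbolic space, $Z=\di X$, and $\cdim Z\le n$. By
Theorem~\ref{thm:BL}, this includes Cayley graphs of infinite hyperbolic
groups with $n=\dim\di G$.

We take $\la=b^{-\ell}\le1/3$, where $\ell$ is a large integer. By
\eqref{eq:product}, there is an integer $m\ge1$ such that for all $x,y\in X$
and $q=\lfloor(x|y)/\ell\rfloor$,
\begin{align}
&|\xi_x\xi_y|\le\la^{q-m+1},\label{eq:near}\\
&j<q+m\quad\text{whenever}\quad |x|,|y|\ge\ell j\ \text{ and }\
|\xi_x\xi_y|\le\la^j.\label{eq:far}
\end{align}

\subsection{Rough isometric embeddings}\label{subsect:rough}

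Theorem~\ref{thm:rough} is the case $N=n+1$ of the following.

\begin{thm}\label{thm:roughspace}
For every $N>n$ there are simplicial trees $T_1,\dots,T_N$ and maps
$f_a:X\to T_a$ such that
$$|f_a(x)f_a(y)|\le|xy|+O(1),\qquad
\sum_{a=1}^N|f_a(x)f_a(y)|=(N-n)|xy|+O(1).$$
\end{thm}

\begin{proof}
Take the family of Theorem~\ref{thm:main}. The vertices of $T_a$ are a root
and the members of color $a$. The parent of a member $U$ is, among the members
of color $a$ and lower level that contain $U$, the one of highest level. If
there is none, the parent is the root. All edges have length $\ell$, and may
be subdivided into unit edges.

Let $\Phi(z,j)$ be the set of members of level $\le j$ that contain $z$. Put
$j(x)=\lfloor|x|/\ell\rfloor$ and $\Phi(x)=\Phi(\xi_x,j(x))$. By (i), the part
$\Phi^a(x)$ of color $a$, together with the root, is a path in $T_a$ starting
at the root. Let $f_a(x)$ be its last vertex. Then
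$$|f_a(x)f_a(y)|=\ell\cdot\#\bigl(\Phi^a(x)\triangle\Phi^a(y)\bigr).$$

Let $q=\lfloor(x|y)/\ell\rfloor$, so that $0\le q\le\min\{j(x),j(y)\}$. By
\eqref{eq:near} and (ii), at most $n$ members of level $\le q-m$ belong to
$\Phi(x)\triangle\Phi(y)$. By \eqref{eq:far} and (i), no member of level
$\ge q+m$ belongs to $\Phi(x)\cap\Phi(y)$. Each of $\Phi(x)$, $\Phi(y)$ has at
most one member of a given level and color. Hence, up to $O(1)$, the number
$\#(\Phi^a(x)\triangle\Phi^a(y))$ is the sum of the numbers of members of
level $>q$ in $\Phi^a(x)$ and in $\Phi^a(y)$.

For one color this sum is at most $j(x)+j(y)-2q$. By (iii), its total over all
colors is $k(j(x)+j(y)-2q)+O(1)$. It remains to note that
$\ell(j(x)+j(y)-2q)=|xy|+O(1)$.
\end{proof}

This embedding is quasi-median. Indeed, let $u$ lie on a geodesic $xy$. The
nonnegative numbers
$$|f_a(x)f_a(u)|+|f_a(u)f_a(y)|-|f_a(x)f_a(y)|$$
have sum $O(1)$, and each is twice the distance from $f_a(u)$ to the segment
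$f_a(x)f_a(y)$.

For a vector $v$ with $N$ coordinates, we have
\begin{equation}\label{eq:holder}
N^{1/p-1}\|v\|_1\le\|v\|_p\le\|v\|_1^{1/p}\,\|v\|_\infty^{1-1/p}.
\end{equation}
So in the $\ell^p$-metric we can take $\alpha=kN^{1/p-1}$ and $\beta=k^{1/p}$.
The distortion is at most $D_{p,N}$, which gives the upper bounds in
Theorem~\ref{thm:distortion}(1),\,(2).

\subsection{Cube complexes}\label{subsect:cube}

\begin{proof}[Proof of Theorem~\ref{thm:cube}]
We prove the statement for $X$, using the family above with $N=n+1$. Write
$U\prec V$ if $U$ has lower level than $V$ and $V\sub U$; the colors may
differ. Let $M$ consist of all finite sets $S$ of pairwise intersecting
members such that $U\prec V\in S$ implies $U\in S$. Join two elements of $M$
by an edge if they differ by one member.

If $S,S'\in M$, then deleting from $S$ a member of highest level in $S\sm S'$
gives an element of $M$. So one can pass from $S$ to $S'$ through $S\cap S'$,
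and the graph distance is $\#(S\triangle S')$. Given $S_1,S_2,S_3\in M$, the
members that belong to at least two of them form an element of $M$, since any
two such members belong to a common $S_i$. Therefore $M$ is a median graph,
that is, the $1$-skeleton of a CAT(0) cube complex \cite{Ch}.

A cube of dimension $t$ has a vertex $S$ with $t$ members each of which can be
deleted. Two members of $S$ of one color are comparable under $\prec$, and the
one of lower level cannot be deleted. Hence $t\le n+1$.

Give the edges length $\ell$, and subdivide into unit cubes. We have
$\Phi(x)\in M$, and $\Phi:X\to M$ is rough isometric by the previous proof. It
remains to see that its image is coarsely dense.

Let $S\in M$ be nonempty, let $V\in S$ have the highest level $j$, and pick
$z\in V$. A member of level $<j$ that does not cut $V$ belongs to $S$ exactly
when it contains $z$. By (ii), $\#(S\triangle\Phi(z,j))\le n+2N$. On a
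geodesic from $o$ to a sufficiently remote term of a sequence converging to
$z$, take the point $x$ with $|x|=\ell j$. Then $(x|z)\ge\ell j-O(1)$, and so
$(\xi_x|z)\ge\ell j-O(1)$. Using (ii) again, we get
$\#(\Phi(z,j)\triangle\Phi(x))=O(1)$.

For $X=G$ the dimension is at least $\asdim G=n+1$ by \cite{Wr}.
\end{proof}

\subsection{Binary trees}

We fold the trees $T_a$ by means of a random labeling. The use of the local
lemma is modeled on the nonrepetitive colorings of \cite{AGHR}.

\begin{proof}[Proof of Theorem~\ref{thm:distortion}(3)]
We keep the notation of sect.~\ref{subsect:rough}, with $Z=\di G$. Fix
$\ep\in(0,1)$ and a color $a$. A {\em chain of length $s$} is a sequence of
$s$ members of color $a$, each the parent of the next. Call a pair of chains
of length $s$ {\em tight} if they have no member in common and, for some
integer $h$, their members have levels in $(h,h+s/\ep]$ and a union of
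diameter at most $\la^h$.

Suppose that a member $W$ of level $j$ occurs in a tight pair of length $s$,
and put $t=s/\ep$. All members of the pair have levels in $[j-t,j+t]$ and lie
within $\la^{j-t}$ of any fixed point of $W$. The members of color $a$ and of
one such level contain disjoint balls of radius $\la^{j+t+1}$. As $Z$ is
doubling, the number of candidates is at most exponential in $t$. A chain of
given length is determined by its last member. So $W$ occurs in at most $B^s$
tight pairs of length $s$, for a constant $B=B(\ep)\ge1$.

Label the members independently and uniformly by letters from an alphabet of
size $A=2^\nu\ge16B$. The two chains of a tight pair of length $s$ spell the
same word with probability $A^{-s}$. Give this event the weight $(4B)^{-s}$.
It shares a member with at most $2sB^i$ events of length $i$, and
$$(4B)^{-s}\prod_{i\ge1}\bigl(1-(4B)^{-i}\bigr)^{2sB^i}
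\ge(4B)^{-s}e^{-4s/3}\ge A^{-s}.$$
This is the hypothesis of the Lov\'asz local lemma \cite[Lemma~5.1.1]{AS}, so
any finite set of these events can be avoided. By compactness, there is a
labeling in which the two chains of every tight pair spell different words.

Let $g_a(x)$ be the word spelled by $\Phi^a(x)$, regarded as a vertex of the
rooted tree of all words, with edges of length $\ell$. Then
$$|g_a(x)g_a(y)|=|f_a(x)f_a(y)|-2\ell s,$$
where $s$ is the length of the longest common prefix of the words spelled by
the chains $\Phi^a(x)\sm\Phi^a(y)$ and $\Phi^a(y)\sm\Phi^a(x)$.

Suppose that $s>n$, and let $h=\lfloor(x|y)/\ell\rfloor-m$. As we saw, at most
$n$ members of these chains have level $\le h$. So the members in positions
$n+1,\dots,s$ of both chains have levels in $(h,\,h+|xy|/\ell+m+1]$. By
\eqref{eq:near}, their union has diameter at most $3\la^{h+1}\le\la^h$. They
form two chains that spell the same word, so this pair is not tight.
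Consequently
$$s\le n+\ep(|xy|/\ell+m+1).$$
Thus $|g_a(x)g_a(y)|\le|xy|+O(1)$ and
$$(k-2N\ep)|xy|-O(1)\le\sum_a|g_a(x)g_a(y)|\le k|xy|+O(1).$$
Writing each letter as $\nu$ binary digits maps the tree of words to the
binary tree and multiplies distances by $\nu/\ell$, up to a bounded error.
Since $\ep$ is arbitrary, \eqref{eq:holder} completes the proof.
\end{proof}

\subsection{Lower bounds for the distortion}

For $n=0$ there is nothing to prove, so let $n=\dim\di G\ge1$. Given a map
$f=(f_a)$ from $G$ to a product of trees, we write $d_a(x,y)=|f_a(x)f_a(y)|$.
The next lemma finds directions in which any $n$ prescribed coordinates stand
still. Its first case rests on the familiar fact that the support of a
top-dimensional cycle has no free faces, compare \cite{BKS}.

\begin{lem}\label{lem:still}
Let $f:G\to T_1\times\dots\times T_N$ be a quasi-isometric embedding. Suppose
that $N=n+1$ or that $f$ is quasi-median. Then there is $K$ with the following
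property. For every set $I$ of $n$ indices, every $x\in G$ and every integer
$L\ge1$, there are $y,y'\in G$ with
$$|xy|,|xy'|\in[L,L+K],\qquad(y|y')_x\le K,$$
and $d_a(x,y),\,d_a(x,y')\le K$ for all $a\in I$.
\end{lem}

\begin{proof}
{\em Case $N=n+1$.} Every metric tree is roughly isometric to the simplicial
tree formed by its points at integer distance from a root. So we can assume
that the product is a cube complex of dimension at most $n+1$. For a simplex
$\si$ of $R$, let $K(\si)$ be the product of the subtrees spanned by the sets
$f_a(\si)$. Lemma~\ref{lem:cycle} applies because $f$ is a quasi-isometric
embedding. It gives a cycle $\zeta$, supported within $O(1)$ of $f(G)$, that
has a nonzero coefficient on some $(n+1)$-cube within $O(1)$ of $f(x)$.

Write this cube as $e\times c$, where $e$ is an edge of the factor $T$ whose
index is not in $I$. For a vertex $v$ of $T$, the face $v\times c$ lies only
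in the cubes $e'\times c$ with $v\in e'$. Hence the edges $e'$ for which
$e'\times c$ has a nonzero coefficient form a subgraph of $T$ without vertices
of degree one. This subgraph contains a line $(v_i)_{i\in\Z}$ with
$v_0\in e$.

Choose $g_i\in G$ with $f(g_i)$ within $O(1)$ of $v_i\times c$. Then $(g_i)$
is a quasi-geodesic with uniform constants, $|xg_0|=O(1)$, and
$d_a(x,g_i)=O(1)$ for $a\in I$. Starting from $g_0$ in each of the two
directions, take the first point at distance at least $L$ from $x$. By the
stability of quasi-geodesics, these points $y$, $y'$ satisfy $(y|y')_x=O(1)$.

{\em Quasi-median case.} After a left translation, we have $x=o=1$. For each
$\xi\in\di G$ choose a geodesic ray from $o$ to $\xi$, and let $y_\xi$ be its
point at distance $L$ from $o$. Then
$(y_\xi|y_\eta)=\min\{L,(\xi|\eta)\}+O(1)$.

For $a\in I$ and a point $v\in T_a$ at distance $K/2$ from $f_a(o)$, let
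$E_{a,v}$ be the set of all $\xi$ such that $d_a(o,y_\xi)>K$ and the segment
$f_a(o)f_a(y_\xi)$ contains $v$. Only finitely many of these sets are
nonempty. If $\xi\in E_{a,v}$, $\eta\in E_{a,v'}$ and $v\ne v'$, then
$d_a(y_\xi,y_\eta)>K$. On the other hand, $|y_\xi y_\eta|=O(1)$ when $\xi$ and
$\eta$ are sufficiently close. So for large $K$ the closures of the sets
$E_{a,v}$ with a fixed $a$ are disjoint.

If $\xi,\eta\in E_{a,v}$, then the segment $f_a(y_\xi)f_a(y_\eta)$ is at
distance at least $K/2$ from $f_a(o)$. A geodesic $y_\xi y_\eta$ comes within
$(y_\xi|y_\eta)+O(1)$ of $o$. Since $f$ is Lipschitz and quasi-median, it
follows that $(\xi|\eta)\ge cK-O(1)$ with a constant $c>0$.

Let $E$ be the set of all $\xi$ with $d_a(o,y_\xi)\le K$ for every $a\in I$.
If the required points do not exist, then $(\xi|\eta)\ge K-O(1)$ for all
$\xi,\eta\in E$. Fix $a\in I$, and merge $\overline E$ into one set with all
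the $\overline{E_{a,v}}$ that meet it. We obtain a finite closed covering of
$\di G$ of multiplicity at most $n$, whose mesh tends to $0$ as $K\to\infty$,
uniformly in $x$ and $L$. For large $K$ this contradicts $\dim\di G=n$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:distortion}]
Let $f$ be as in Lemma~\ref{lem:still}, with constants $\alpha$, $\beta$ for
the $\ell^p$-metric, and let $k=N-n$. Fix $x_0\in G$ and a large $L$. For
$i=1,\dots,N$, apply the lemma at $x_{i-1}$ to $I_i=\{i,\dots,i+n-1\}$, with
indices taken modulo $N$. By \eqref{eq:delta}, one of the two resulting
points, which we call $x_i$, satisfies $(x_0|x_i)_{x_{i-1}}=O(1)$. Hence
$|x_0x_N|\ge NL-O(1)$.

Put $u_{ia}=d_a(x_{i-1},x_i)$ for $a\notin I_i$, and $u_{ia}=0$ otherwise.
Then $d_a(x_0,x_N)\le\sum_iu_{ia}+O(1)$, and this sum has at most $k$ nonzero
terms. For $p<\infty$, H\"older's inequality gives
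$$\sum_a\Bigl(\sum_iu_{ia}\Bigr)^p\le k^{p-1}\sum_i\sum_au_{ia}^p
\le k^{p-1}N\bigl(\beta L+O(1)\bigr)^p.$$
Therefore $\alpha NL\le k^{1-1/p}N^{1/p}\beta L+O(1)$. For $p=\infty$ the same
inequality is immediate. Letting $L\to\infty$, we get
$\beta/\alpha\ge D_{p,N}$.
\end{proof}

\begin{pro}\label{pro:proper}
Let $n\ge1$, and let $f$ be a rough isometric embedding of $G$ into the
$\ell^1$-product of metric trees $T_1,\dots,T_{n+1}$. Then none of the trees
is a proper metric space.
\end{pro}

\begin{proof}
Suppose that $T_1$ is proper, and fix a large $L$. Lemma~\ref{lem:still},
applied at one point with $1\in I$ and with growing lengths, gives an infinite
sequence $x_i\in G$ such that $d_1(x_i,x_j)=O(1)$ and $|x_ix_j|\ge L$ for
$i\ne j$. Applied at $x_i$ with $I=\{2,\dots,n+1\}$, it gives $y_i$ with
$d_1(x_i,y_i)=L+O(1)$ and $d_a(x_i,y_i)=O(1)$ for $a\ne1$.

By properness, $d_1(y_i,y_j)\le1$ for some $i\ne j$. Let $D=|x_ix_j|$.
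Computing in the product, we find that up to $O(1)$,
$$|y_iy_j|=D,\qquad|x_iy_i|=|x_jy_j|=L,\qquad|x_iy_j|=|x_jy_i|=D+L.$$
The four point condition for hyperbolicity yields
$2D+2L\le\max\{2D,2L\}+O(1)$. Since $D\ge L$, this fails for large $L$.
\end{proof}

\subsection{The mesh in Gromov's formula}

\begin{proof}[Proof of Theorem~\ref{thm:mesh}]
{\em The upper bound.} We prove it for any $X$ as in
sect.~\ref{subsect:rough}. Take the family of Proposition~\ref{pro:nested}
with $N=n+1$. For $j\ge1$, assign each $z\in Z$ to the member of level $j$
that contains it and has the least color. This defines a partition $\cP_j$ of
$Z$ of mesh at most $\la^j$. For $j\le0$ put $\cP_j=\{Z\}$. Among the members
of level $j$ that contain a set $B$, at most one is assigned points of $B$. So
$B$ meets at most $1+c_j(B)$ classes of $\cP_j$, where $c_j(B)$ is the number
of members of level $j$ that cut $B$.

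We can assume that $r\ge\ell$. For $i\ge0$ put
$$A_i=\{x:ir\le|x|<(i+1)r\},\qquad j_i=\lfloor(i-1)r/\ell\rfloor-m-1.$$
The integers $j_i$ increase strictly. Partition $A_i$ according to the class
of $\xi_x$ in $\cP_{j_i}$. If $x,y\in A_i$ lie in one part, then
$(x|y)\ge(i-1)r-O(1)$ by \eqref{eq:product}. Thus
$$|xy|\le2(i+1)r-2(i-1)r+O(1)=4r+O(1).$$

Let $E\sub X$ be nonempty with $\diam E\le r$. Choose the largest $i$ for
which there is a point $u\in E\cap A_i$. Then $E\sub A_{i-1}\cup A_i$, and
$(x|u)\ge|u|-|xu|\ge(i-1)r$ for all $x\in E$. By \eqref{eq:near}, the set
$B=\{\xi_x:x\in E\}$ has diameter at most $2\la^{j_i+2}\le\la^{j_i+1}$. By
(ii), the number of parts that meet $E$ is at most
$$2+c_{j_{i-1}}(B)+c_{j_i}(B)\le n+2.$$

{\em The lower bound.} Let $n\ge1$ and let $r$ be large. Consider a uniformly
bounded partition of $G$ in which each set of diameter at most $r$ meets at
most $n+2$ parts. For a simplex $\si$ of $R$, let $K(\si)$ be the simplex
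whose vertices are the parts that meet $\si$. The union $Q$ of these simplices
is locally finite and has dimension at most $n+1$.

Take $\zeta$ and $\theta$ from Lemma~\ref{lem:cycle}. Call two
$(n+1)$-simplices in the support of $\zeta$ adjacent if they share an
$n$-face. The restriction of $\zeta$ to each component of this adjacency graph
is a cycle. The cochain $\theta$ has finite support, kills finite cycles and
does not kill $\zeta$. Hence some component $\Sigma$ is infinite. Every
$n$-face of a simplex of $\Sigma$ lies in a second simplex of $\Sigma$.

We claim that some finite subfamily of $\Sigma$ has more simplices than
vertices. Grow a subfamily by adding one adjacent simplex at a time. Each step
adds at most one vertex, so it suffices to arrange infinitely many steps that
add none. Suppose that a step has added a vertex $u$. As long as the latest
simplex contains $u$ and has brought a new vertex $u'$, choose an $n$-face of
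it containing $u$ and $u'$, and add a second simplex of $\Sigma$ through this
face. That simplex has not been used before, because it contains $u'$. Only
finitely many simplices contain $u$, so we reach a step that adds no vertex.
This proves the claim.

For $\Delta\in\Sigma$ choose $\si$ with $K(\si)=\Delta$ and a point
$v_\Delta\in\si$. Recall that $\diam\si\le d$, and let
$\rho=\lfloor r-d\rfloor$. The closed $\rho$-ball about $v_\Delta$ is covered
by the $n+2$ parts that are the vertices of $\Delta$. Also
$|v_\Delta v_{\Delta'}|>r-2d$ for $\Delta\ne\Delta'$, since together these
simplices have at least $n+3$ vertices.

Fix $n+3$ rays from $1$ to distinct points of $\di G$, and translate them to
$v_\Delta$. Two of their points at distance $\rho$ from $v_\Delta$ lie in the
same part, which is a vertex of $\Delta$. Assign this vertex to $\Delta$. The
Gromov product of the two points with respect to $v_\Delta$ is $O(1)$.

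By the claim, some part $P$ is assigned to two simplices
$\Delta\ne\Delta'$. Write $v=v_\Delta$ and $v'=v_{\Delta'}$. By
\eqref{eq:delta}, we can choose $y\in P$ with $|vy|=\rho$ and $(y|v')_v=O(1)$,
and then $y'\in P$ with $|v'y'|=\rho$ and $(y|y')_{v'}=O(1)$. It follows that
$$\diam P\ge|yy'|\ge2\rho+|vv'|-O(1)\ge3r-O(1).\qedhere$$
\end{proof}

\end{document}
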